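\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{prop}{Proposition}[section]
\newtheorem{theo}[prop]{Theorem}
\newtheorem{lemm}[prop]{Lemma}
\newtheorem{atheorem}{Theorem}
\renewcommand{\theatheorem}{\Alph{atheorem}}
\numberwithin{equation}{section}
\newcommand{\HH}{\mathbb H}
\newcommand{\C}{\mathbb C}
\newcommand{\T}{\mathcal T}
\newcommand{\Sg}{\mathcal S}
\newcommand{\one}{\mathbf 1}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\Vol}{\operatorname{Vol}}
\newcommand{\step}[1]{\medskip\noindent\underline{\it Step #1.}\ }

\begin{document}

\title[Convergence of the CR Yamabe flow]{On the problem of convergence of the CR Yamabe flow in all dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the long time behavior of the CR Yamabe flow on a closed strictly pseudoconvex CR manifold. We prove that the flow converges from every initial contact form in all dimensions at least five, and in dimension three when the manifold is embeddable. No assumption is made on the Chern curvature, the initial energy or the mass.

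The main step is a comparison argument in a complex filling of the manifold. It produces, at every center and every small scale, a bubble whose energy is no larger than that of the sphere, up to an arbitrarily small error.
\end{abstract}

\maketitle
\setcounter{section}{-1}

\section{Introduction and statement of results}

Let $M$ be a smooth, closed, connected, strictly pseudoconvex CR manifold of dimension $2n+1$. For a positive contact form $\theta$, denote by $R_\theta$ the Webster scalar curvature, by $dV_\theta=\theta\wedge(d\theta)^n$ the volume form, and by $\bar R_\theta$ the average of $R_\theta$. The CR Yamabe constant $Y(M)$ is the infimum of $\bar R_\theta$ over contact forms of volume one. By the work of Jerison--Lee \cite{JL1,JL2,JL3}, Gamara \cite{Ga} and Gamara--Yacoub \cite{GY}, $M$ always carries a contact form of constant curvature. The CR Yamabe flow
\begin{equation}\label{flow}
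\partial_t\theta=-(R_\theta-\bar R_\theta)\,\theta,
\end{equation}
studied by Chang--Cheng \cite{ChCh}, is the natural way to deform a given contact form towards such a solution. The basic question is whether it converges.

For the Riemannian Yamabe flow this question was settled by Brendle \cite{Br1,Br2}, after the work of Ye \cite{Ye} and Schwetlick--Struwe \cite{SS}, by means of the positive mass theorem. For \eqref{flow}, convergence is known when $Y(M)<0$ (Zhang \cite{Zh}) and when $Y(M)=0$ (Sheng--Wang \cite{SW}). When $Y(M)>0$, Ho \cite{Ho} proved that the solution exists for all time, and that it converges on the standard sphere.

There are also negative results. On the Rossi spheres, which are three dimensional and not embeddable, the mass can be negative \cite{CMY2}. Afeltra--Pinamonti--Ho \cite{APH} have recently shown that the flow can indeed fail to converge.

Our main result is the following.

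\begin{atheorem}\label{A}
Let $M$ be a closed connected strictly pseudoconvex CR manifold of dimension $2n+1$ with $Y(M)>0$. If $n=1$, assume that $M$ is embeddable. Then for every initial contact form, the solution $\theta(t)$ of \eqref{flow} converges smoothly to a contact form $\theta_\infty$ of constant Webster scalar curvature. Moreover, there is $\alpha>0$ such that $\|\theta(t)-\theta_\infty\|_{C^j}=O(t^{-\alpha})$ for every $j$.
\end{atheorem}

Together with \cite{Zh,SW}, this shows that the CR Yamabe flow converges on every closed strictly pseudoconvex CR manifold of dimension at least five. The closest earlier result is due to Ho--Sheng--Wang. We quote it with the positivity of the mass as a hypothesis.

\begin{theo}[\cite{HSW}]\label{HSW}
Suppose $Y(M)>0$, and that either $n=1$ or $M$ is spherical. If the CR mass is positive at every point, then the flow \eqref{flow} converges.
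\end{theo}

Theorem \ref{A} differs from Theorem \ref{HSW} in two respects. First, it allows arbitrary CR structures when $n\ge2$. The Riemannian counterpart of this step is the passage from \cite{Br1} to \cite{Br2}, where the test functions have to be corrected according to the order of vanishing of the Weyl tensor. Second, no mass enters the statement or the proof. Thus the result is also new for the spherical five-manifolds not covered by the positive mass theorems of \cite{CCY,CC}; see the survey \cite{Che}. For $n=1$ it recovers what follows from \cite{HSW,CMY1,Ta}.

Our starting point is the argument by which Chang--Ge \cite{CG} exclude boundary blow-up for Poincar\'e--Einstein metrics, and which builds on Dutta--Javaheri \cite{DJ} and Li--Qing--Shi \cite{LQS}. There, the distance from an interior point induces a conformal factor on the boundary. Comparison geometry in the interior bounds its Sobolev quotient by the sharp constant, and in the blow-up limit it is an extremal function.

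We carry this idea over to a complex filling of $M$. The distance function is replaced by an approximation of the pluricomplex Green function, and the pole is sent to the boundary. Put
$$
m=n+1,\qquad p=2+\frac2n,\qquad q=\frac{p}{p-1},\qquad \nu=(2\pi nm)^m .
$$
The sphere with curvature one has volume and total curvature both equal to $\nu$. In the next statement $L$ is the CR Yamabe operator and $d$ the Carnot--Carath\'eodory distance of a background contact form. The Jerison--Lee extremals $U_a$ are parametrized by the points $a$ of the Siegel domain $\Sg$, and $\T_kU_a$ is the copy of $U_a$ on $M$ with center $\xi_k$ and scale $s_k$. Precise definitions are in Section \ref{S1}.

\begin{atheorem}\label{B}
Assume $M$ is embeddable. Let $\xi_k\in M$, $s_k\to0$ and $\eta_k>0$ be arbitrary sequences, and let $K\subset\Sg$ be compact. For large $k$ there are smooth positive functions $\phi_{k,a}$ on $M$, depending continuously on $a\in K$, such that:
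\begin{enumerate}
\item $\int\phi_{k,a}^p\ge\nu$ and $\int\phi_{k,a}L\phi_{k,a}\le\nu+\eta_k$;
\item $\phi_{k,a}\le C s_k^n\,(s_k+d(\cdot,\xi_k))^{-2n}$, with $C$ independent of $k$ and $a$;
\item $\|\phi_{k,a}-\T_kU_a\|_{p}\to0$ uniformly in $a$.
\end{enumerate}
\end{atheorem}

The point of (1) is that $\eta_k$ may be as small as we like compared with $s_k$. From Theorem \ref{B} we derive a one-sided \L ojasiewicz inequality that holds at every energy level, whether or not bubbles form.

\begin{atheorem}\label{C}
Let $M$ be as in Theorem \ref{A} and let $R_*>0$. There are $\delta,C>0$ and $\gamma\in(0,1)$ such that every contact form $\theta$ of volume one with $R_*\le\bar R_\theta\le R_*+\delta$ satisfies
$$
\bar R_\theta-R_*\le C\,\|R_\theta-\bar R_\theta\|_{L^q(dV_\theta)}^{1+\gamma}.
$$
\end{atheorem}

The reduction of Theorem \ref{A} to such an inequality, and the overall plan of its proof, are due to Brendle \cite{Br1}, who combined the method of Simon \cite{Si} with energy estimates of Bahri--Coron type \cite{BC}. His estimates require the test functions to solve the Yamabe equation with a controlled error, and Theorem \ref{B} gives no such control. We therefore work with the dual functional and glue the bubbles on disjoint sets. Properties (1)--(3) are then enough.

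The paper has two parts. Part I proves Theorem \ref{B}. Section \ref{S1} introduces the filling and the coordinates, Section \ref{S2} contains the comparison inequality, and Section \ref{S3} describes what happens as the pole approaches the boundary. Part II concerns the flow. Section \ref{S4} contains the blow-up analysis, and Theorems \ref{C} and \ref{A} are proved in Sections \ref{S5} and \ref{S6}. Embeddability is needed only for Theorem \ref{B}.

\bigskip
\noindent{\large PART I: Construction of the test functions.}

\section{Adapted defining function, adapted coordinates}\label{S1}

\subsection{The model}
We write $d^c=\frac i2(\bar\partial-\partial)$, so that $dd^c=i\partial\bar\partial$. We use the conventions $d\theta=ih_{\alpha\bar\beta}\theta^\alpha\wedge\theta^{\bar\beta}$ and $R=h^{\alpha\bar\beta}R_{\alpha\bar\beta}$. On the unit sphere of $\C^m$, the form $d^c|z|^2$ has curvature $nm$ and volume $(2\pi)^m$.

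Let $r_0=|z|^2-\re w$ on $\C^n\times\C$ and $\Sg=\{r_0<0\}$. Let $\HH=\partial\Sg$ be the Heisenberg group, with contact form $\Theta=d^cr_0$. For $a=(a',a_0)\in\Sg$ put
$$
\mathcal G_a=\log\Big(1-\frac{4r_0(a)\,r_0}{|w+\bar a_0-2z\cdot\bar a'|^2}\Big),\qquad
U_a=\Big(\frac{4nm\,|r_0(a)|}{|w+\bar a_0-2z\cdot\bar a'|^2}\Big)^{n/2}.
$$
Then $\mathcal G_a=\log|\mathcal C_a|^2$ for a biholomorphism $\mathcal C_a$ from $\Sg$ to the unit ball sending $a$ to $0$. On $\HH$ we have $U_a^{2/n}\Theta=nm\,d^c\mathcal G_a$. This contact form has curvature one, and $\int_\HH U_a^p=\nu$.

\subsection{The filling}
If $n\ge2$, then $M$ is automatically embeddable \cite{BdM}. An embeddable $M$ bounds a connected, relatively compact, strictly pseudoconvex domain $\Omega$ in a complex manifold of dimension $m$; see \cite{HL} and \cite[Theorem 8.1]{Le}.

Take the Remmert reduction of a slightly larger domain and embed it in a Euclidean space. We obtain a holomorphic map $F$ defined near $\overline\Omega$ and finitely many points $o_j$, possibly none, with the following property. The sets $E_j=F^{-1}(o_j)$ are compact subsets of $\Omega$, and $F$ is an embedding off $E=\bigcup E_j$. By Hironaka's theorem we may assume, after blowing up, that each point of $E_j$ has coordinates $\zeta$ in which
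\begin{equation}\label{snc}
\log|F-o_j|^2=\sum_{i=1}^m d_i\log|\zeta_i|^2+\text{smooth},\qquad d_i\ge0 .
\end{equation}
Off $E$, the form $\beta=dd^c|F|^2$ is the K\"ahler form of a complex submanifold of Euclidean space. Hence
$$
\Gamma:=-\operatorname{Ric}(\beta)\ge0 .
$$

Fix a smooth defining function $r$, negative in $\Omega$, such that $dd^cr\ge\beta$ and $r=c|F|^2+\text{const}$ near $E$. To obtain it, make a strictly plurisubharmonic local defining function constant in the interior by a convex truncation, add a small cut-off multiple of $|F|^2$, and rescale.

Our background contact form is $\theta_0=d^cr|_M$. Integrals and norms on $M$ refer to $dV_{\theta_0}$ unless stated otherwise. Let $\Delta_b\ge0$ be the sublaplacian and $L=p\Delta_b+R_{\theta_0}$. For $\theta=u^{2/n}\theta_0$ we have $dV_\theta=u^pdV_{\theta_0}$ and $R_\theta=u^{1-p}Lu$.

\subsection{Coordinates and frames}
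Each $y\in M$ has holomorphic coordinates $(z_y,w_y)$ centered at $y$, on a neighborhood $O_y$ of uniform size away from $E$, in which
\begin{equation}\label{normal}
r=-\re w_y+|z_y|^2+c_y|w_y|^2+O(|z_y|^3+|w_y|^3),\qquad c_y\ge c>0 .
\end{equation}
All bounds are uniform in $y$. In any other holomorphic coordinates, with $\Delta=x-y$,
\begin{equation}\label{levi}
w_y(x)=-2r_j(y)\Delta_j-r_{jl}(y)\Delta_j\Delta_l+O(|\Delta|^3).
\end{equation}
After shrinking $O_y$, we have $|z_y|^2\le2\re w_y$ on $\overline\Omega\cap O_y$. Recall also that $|w_y|$ is comparable to $d(\cdot,y)^2$ on $M\cap O_y$, and that small $d$-balls $B(y,s)$ have volume comparable to $s^{2m}$ \cite{FS,NSW}.

A \emph{frame} is a sequence $(\xi_k,s_k)$ with $\xi_k\in M$ and $s_k\to0$. For $(z,w)\in\HH$ with $s_k^2|w|$ less than a small fixed constant, let $\iota_k(z,w)$ be the point of $M$ at which $z_{\xi_k}=s_kz$ and $\operatorname{Im}w_{\xi_k}=s_k^2\operatorname{Im}w$. By \eqref{normal}, in the dilated coordinates $s_k^{-2}r\to r_0$ in $C^\infty_{loc}$. So the pseudohermitian structures $s_k^{-2}\iota_k^*\theta_0$ converge to that of $\HH$.

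For $f\in L^b(\HH)$ we define $\T_kf=s_k^{-2m/b}f\circ\iota_k^{-1}$, extended by zero. The exponent $b$ will be clear from the context; it is $p$ for conformal factors such as $U_a$. The operators $\T_k$ are uniformly bounded and $\|\T_kf\|_b\to\|f\|_b$. Finally we set
$$
V_k=s_k^n\,(s_k+d(\cdot,\xi_k))^{-2n}.
$$

\section{A comparison inequality for the total Webster curvature}\label{S2}

\subsection{An outline}
Suppose for a moment that $\Omega\subset\C^m$, and that its pluricomplex Green function $v$ with pole $x$ is smooth and nondegenerate. The contact form $d^cv|_M$ has volume $(2\pi)^m$. The logarithm of the Levi determinant of $v$ is subharmonic along the leaves of the Monge--Amp\`ere foliation, as observed by Bedford--Burns \cite{BB}. Its flux through $M$ is a negative multiple of the total Webster curvature, and its flux at $x$ is the same as for the ball. This suggests that the total curvature is at most that of the sphere.

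The same mechanism underlies the convexity of the K-energy \cite{BeBe,CLP}. In general $v$ is not smooth and the filling is singular. So we solve a nondegenerate equation on a domain with holes, as in Guan \cite{Gu}, and we place poles of small weight $\kappa$ at the singular points.

\subsection{The approximate Green function}
Let $K'$ be a compact subset of a coordinate patch in $\Omega\setminus E$, with coordinates $\zeta$. For $x\in K'$ and $0<\kappa<1$ put
$$
\rho_x=\chi\log|\zeta-\zeta(x)|^2+Ar,\quad
\rho_E=\sum_j\chi_j\log|F-o_j|^2+A'r,\quad \rho=\rho_x+\kappa\rho_E .
$$
Here $\chi$ is supported in the patch and equals one near $K'$, and $\chi_j$ is supported near $E_j$ and equals one in a smaller neighborhood of $E_j$. The constants are chosen so that $dd^c\rho_x\ge\beta$ and $dd^c\rho_E\ge\beta$ away from the poles. Both functions are nonpositive, and $\rho_E$ does not depend on $K'$.

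For large $T$ let $\Omega_T=\overline\Omega\cap\{\rho\ge-T\}$. Its inner boundary $N=\{\rho=-T\}$ consists of a part $N_0$ around $x$ and parts $N_j$ around the $E_j$. It is smooth, as Step 3 below shows.

The theorem of Guan--Li \cite[Theorem 1.1]{GL} states that the nondegenerate Monge--Amp\`ere Dirichlet problem on a compact Hermitian manifold with boundary has a smooth solution whenever it has a smooth strictly plurisubharmonic subsolution. For $0<\epsilon\le\kappa^m$ the function $\rho$ is such a subsolution. Hence there is a unique strictly plurisubharmonic $v\in C^\infty(\Omega_T)$ with
\begin{equation}\label{MA}
(dd^cv)^m=\epsilon\beta^m,\qquad v=0\text{ on }M,\qquad v=-T\text{ on }N,
\end{equation}
and $\rho\le v\le0$.

\begin{prop}\label{comparison}
Fix $K'$ and $\kappa$. If $T$ is large enough, and then $\epsilon$ is small enough, the following hold for all $x\in K'$.
\begin{enumerate}
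\item $\theta_x=d^cv|_M$ is a positive contact form depending continuously on $x$.
\item With a constant $C_\Omega$ that depends only on $\Omega$ and $F$,
$$
\Vol(\theta_x)\ge(2\pi)^m,\qquad \int_MR_{\theta_x}dV_{\theta_x}\le nm(2\pi)^m+C_\Omega\kappa .
$$
\item Let $\psi\le0$ be plurisubharmonic and smooth on $\overline\Omega\setminus\{x\}$, with $\psi\le\log|\zeta-\zeta(x)|^2+O(1)$ near $x$. Then $v\ge(1+\kappa)(\psi+\kappa\rho_E)$ on $\Omega_T$.
\end{enumerate}
\end{prop}

\begin{proof}
Constants in this proof may depend on $K'$ and $\kappa$, but not on $x$, $T$ or $\epsilon$ unless indicated.

Write $dv=\lambda\,dr$ on $M$. Since $v\ge\rho$, we have $\lambda\le C$. Comparing $v$ with the $\beta$-harmonic function with the same boundary values, Hopf's lemma gives $\lambda\ge c_T>0$. The domains $\Omega_T$ vary smoothly with $x$, and the linearization of \eqref{MA} is invertible. So uniqueness and the implicit function theorem give (1).

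\step1 Let $\omega=dd^cv$, and put
$$
P=|\partial v|_\omega^2-v>0,\qquad\Phi=\log(\epsilon P).
$$
We claim that
\begin{equation}\label{bochner}
(dd^c\Phi+\Gamma)\wedge\omega^n\ge0 .
\end{equation}
By \eqref{MA}, $\operatorname{Ric}(\omega)=-\Gamma$. Take covariant derivatives in a unitary frame for $\omega$. Since $v_{j\bar l}=\delta_{jl}$, we get
$$
P_l=v_{jl}v_{\bar j},\qquad P_{l\bar l}=\sum|v_{jl}|^2-\Gamma_{j\bar l}v_{\bar j}v_l .
$$
As $|\partial v|^2\le P$, we have $|\partial P|^2\le P\sum|v_{jl}|^2$. Therefore
$$
\Phi_{l\bar l}\ge-P^{-1}\Gamma_{j\bar l}v_{\bar j}v_l\ge-\operatorname{tr}_\omega\Gamma,
$$
which is \eqref{bochner}.

\step2 Write $dV=d^cv\wedge\omega^n$ on $M$ and on $N$, both oriented so that $dV>0$. We claim that
\begin{equation}\label{key}
\frac1n\int_MR_{\theta_x}dV\le m\int_M\frac{dV}P+\frac1T\Big(\int_N\Phi\,dV-\int_M\Phi\,dV+\int_{\Omega_T}\Phi\,\omega^m\Big).
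\end{equation}
The formula of Li--Luk \cite[Theorem 1.1]{LL} expresses the Webster Ricci form of $d^cv|_M$, in local coordinates, as the restriction to the contact distribution of
$$
-dd^c\log\big(P\det v_{j\bar l}\big)+\frac mP\,\omega=-dd^c\Phi-\Gamma+\frac mP\,\omega .
$$
We wedge with $d^cv\wedge\omega^{n-1}$ and use Stokes' theorem on $M$. This gives
\begin{equation}\label{total}
\frac1n\int_MR_{\theta_x}dV=-\int_Md^c\Phi\wedge\omega^n-\int_M\Gamma\wedge d^cv\wedge\omega^{n-1}+m\int_M\frac{dV}P .
\end{equation}
Next, by Green's identity,
$$
\int_{\Omega_T}(v+T)\,dd^c\Phi\wedge\omega^n=T\int_Md^c\Phi\wedge\omega^n-\int_M\Phi\,dV+\int_N\Phi\,dV+\int_{\Omega_T}\Phi\,\omega^m .
$$
Since $\Gamma\ge0$, the form $\Gamma\wedge d^cv\wedge\omega^{n-1}$ is nonnegative on $N$. Hence
$$
\int_{\Omega_T}(v+T)\,\Gamma\wedge\omega^n\le T\int_{\Omega_T}\Gamma\wedge\omega^n\le T\int_M\Gamma\wedge d^cv\wedge\omega^{n-1}.
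$$
The left hand sides of the last two displays have a nonnegative sum, by \eqref{bochner} and $v+T\ge0$. Together with \eqref{total} this proves \eqref{key}.

\step3 Write $dv=\mu\,d\rho$ on $N$, so that $\mu\ge1$. We claim that as $T\to\infty$, uniformly in $\epsilon$,
\begin{equation}\label{mu}
\mu\le1+o(1)\ \text{ on }N_0,\qquad\mu\le m+o(1)\ \text{ on }N_j .
\end{equation}
Given $y\in N$, we choose a holomorphic disc $\{|\tau|<2\sigma\}$ of fixed size through $y$, on which
$$
\rho=c\log|\tau|^2+h(\tau)+\text{const},
$$
with $c>0$ in a fixed finite set and $h$ bounded in $C^3$. Put $t=|\tau(y)|$.

If $y\in N_0$, we take the complex line through $x$ and $y$. Then $c=1$ and $T\le\log t^{-2}+C$. If $y\in N_j$, we use one of finitely many charts \eqref{snc} covering $E_j$. We vary the coordinate $\zeta_i$ for which $d_i\log|\zeta_i(y)|^{-2}$ is largest, and freeze the others. Then $c=\kappa d_i$ and $T\le mc\log t^{-2}+C$. In both cases $t\to0$ as $T\to\infty$.

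After dilating the disc by $1/t$, the function $\rho+T$ differs from $c\log|\tau|^2$ by $o(1)$ in $C^2_{loc}$. So the gradient of $\rho$ along the disc has length $(2c+o(1))/t$ at $y$. Also, $\{\rho\le-T\}$ contains a round disc of radius $t'=(1+o(1))t$ tangent to its boundary at $y$.

Consider the concentric annulus with radii $t'$ and $\sigma$, and the harmonic function on it with boundary values $-T$ and $0$. It dominates the subharmonic function $v$ on the part of the annulus lying in $\Omega_T$, with equality at $y$. Thus the gradient of $v$ along the disc is at most $T/(t'\log(\sigma/t'))$ at $y$. Dividing the two gradients gives \eqref{mu}.

\step4 We estimate the terms in \eqref{key}. Put $J[f]=m\,df\wedge d^cf\wedge(dd^cf)^n/\beta^m$. Then $e^\Phi=J[v]-\epsilon v$, so
$$
e^\Phi=\lambda^{m+1}J[r]\ \text{ on }M,\qquad e^\Phi=\mu^{m+1}J[\rho]+\epsilon T\ \text{ on }N .
$$
On $M$ we have $dV=\lambda^mdV_{\theta_0}$ and $c_T\le\lambda\le C$. Since $-\lambda^m\log\lambda$ is bounded above,
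$$
\int_M\frac{dV}P\le C_T\,\epsilon,\qquad-\int_M\Phi\,dV\le C .
$$
By Stokes' theorem, $\int_{\Omega_T}\omega^m\le\int_MdV$ and $\int_{\Omega_T}dv\wedge d^cv\wedge\omega^n\le T\int_MdV$. Using $\Phi\le e^\Phi$, we get
$$
\int_{\Omega_T}\Phi\,\omega^m\le\epsilon\int_{\Omega_T}e^\Phi\beta^m=\epsilon\int_{\Omega_T}P\,\omega^m\le C_T\,\epsilon .
$$
Near $E_j$ we have $d\rho\wedge d^c\rho+dd^c\rho\le C|F-o_j|^{-2}\beta$, hence $J[\rho]\le C|F-o_j|^{-2m}$. The same estimate holds near $x$. With \eqref{mu} this gives
$$
\Phi\le mT+C\ \text{ on }N_0,\qquad\Phi\le mT/\kappa+C\ \text{ on }N_j .
$$
On $N$ we have $dV=\mu^md^c\rho\wedge(dd^c\rho)^n$. As $T\to\infty$, the integrals of $d^c\rho\wedge(dd^c\rho)^n$ over $N_0$ and $N_j$ decrease to $(2\pi)^m$ and $(2\pi\kappa)^m\mathfrak m_j$ respectively. Here $\mathfrak m_j$ is the multiplicity of $F(\Omega)$ at $o_j$. This follows from Thie's theorem and the comparison theorem for Lelong numbers \cite[Chapter III, \S7]{De}. Altogether,
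$$
\frac1n\int_MR_{\theta_x}dV\le m(2\pi)^m\Big(1+m^m\kappa^n\sum_j\mathfrak m_j\Big)+o(1)+C_T\,\epsilon,
$$
where $o(1)\to0$ as $T\to\infty$. Also $\int_MdV\ge\int_{N_0}dV\ge(2\pi)^m$, since $\mu\ge1$. This proves (2).

\step5 Let $\psi$ be as in (3). By the Schwarz lemma for subharmonic functions, $\psi\le\log|\zeta-\zeta(x)|^2+C$ on a fixed ball about $x$, with $C$ independent of $\psi$. Therefore $\psi+\kappa\rho_E\le-T+C$ on all of $N$. For large $T$, the function $(1+\kappa)(\psi+\kappa\rho_E)$ is thus at most $v$ on $\partial\Omega_T$. It is a subsolution of \eqref{MA}, because $dd^c\rho_E\ge\beta$ and $\epsilon\le\kappa^m$. The comparison principle gives (3).
\end{proof}

\section{Proof of Theorem \ref{B}}\label{S3}

We drop the index $k$. For $a\in K$, let $x$ be the point with $(z_\xi,w_\xi)=(sa',s^2a_0)$. For small $s$ these points form a compact set $K'\subset\Omega\setminus E$. Apply Proposition \ref{comparison} with $\kappa\le s^2$ so small that $(nm)^nC_\Omega\kappa\le\eta$. With $dv=\lambda\,dr$ on $M$ as before, define
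$$
\phi=(nm\lambda)^{n/2},\qquad\text{so that}\quad\phi^{2/n}\theta_0=nm\,\theta_x .
$$
Property (1) and the continuity in $a$ follow from the proposition. It remains to bound $\lambda$ from above.

\step1 \emph{Barriers.} Let $y\in M$ and $0<\tau\le\frac12$. By \eqref{normal}, the map $\Psi=(\sqrt{1-\tau}\,z_y,w_y)$ sends a neighborhood of $y$ in $\overline\Omega$ into $\overline\Sg$. The size of the neighborhood depends only on $\tau$. Let $\chi$ be a cut-off function supported there and equal to one near $y$. If $x$ is close to $y$, the $C^2$ norm of $\mathcal G_{\Psi(x)}\circ\Psi$ on $\overline\Omega\cap\operatorname{supp}d\chi$ is at most $C_\tau|w_y(x)|$. So, after enlarging $C_\tau$, the function
$$
\psi_{y,\tau}=\chi\cdot\mathcal G_{\Psi(x)}\circ\Psi+C_\tau|w_y(x)|\,r
$$
satisfies the hypotheses of Proposition \ref{comparison}(3).

\step2 \emph{The estimate near the center.} The functions $v$, $\psi_{y,\tau}$ and $\rho_E$ all vanish at $y$. Comparing their normal derivatives, we obtain
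$$
\lambda(y)\le(1+\kappa)\Big(\frac{4|r_0(\Psi(x))|}{|w_y(x)|^2}+C_\tau|w_y(x)|+C\kappa\Big).
$$
Take $y=\iota_k(z,w)$ with $(z,w)$ in a compact subset of $\HH$. By \eqref{levi} and the convergence $s^{-2}r\to r_0$,
$$
s^{-2}w_y(x)\to a_0+\bar w-2\bar z\cdot a',\qquad s^{-2}r(x)\to r_0(a).
$$
By \eqref{normal}, $r_0(\Psi(x))=r(x)+O(\tau s^2)+O(s^3)$. Letting $k\to\infty$ and then $\tau\to0$, we get
\begin{equation}\label{sharp}
s^n\phi\circ\iota_k\le U_a+o(1),
\end{equation}
locally uniformly on $\HH$ and uniformly in $a\in K$.

\step3 \emph{The estimate away from the center.} Let $y\in M$ with $D:=d(y,\xi)\ge C_0s$, where $C_0$ is a large constant depending on $K$. Put $\sigma=c_0D$ with $c_0$ small, and let
$$
Z=\{y'\in\overline\Omega\cap O_y:\ |w_y(y')|\le\sigma^2\}.
$$
We first show that
\begin{equation}\label{lower}
v\ge-A\ \text{ on }Z,\qquad A=Cs^2/D^2 .
\end{equation}
Suppose $D$ is small. Points of $Z$ lie within Euclidean distance $C\sigma$ of $y$, and $dw_\xi-dw_y=O(D)$ at $y$. So $|w_\xi-w_\xi(y)|\le C(\sigma^2+\sigma D)$ on $Z$, and hence $|w_\xi|\ge cD^2$ there. In particular $Z$ stays away from the poles, and we may assume that $T$ is so large that $Z\subset\Omega_T\setminus N$.

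The formula for $\mathcal G_a$ gives $\psi_{\xi,1/2}\ge-Cs^2/|w_\xi|$ wherever $|w_\xi|\ge Cs^2$. If instead $D$ is bounded below, then $Z$ stays a fixed distance from $\xi$, and $\psi_{\xi,1/2}\ge-Cs^2$ on $Z$. In both cases \eqref{lower} follows from Proposition \ref{comparison}(3) and $\kappa\le s^2$.

Now consider the pluriharmonic function
$$
h=-\re\frac{w_y}{\sigma^2+w_y}.
$$
It is nonpositive on $Z$, it equals $-\frac12$ where $|w_y|=\sigma^2$, and it vanishes at $y$, where $dh=\sigma^{-2}dr$. The function $2Ah+\kappa r$ is a subsolution of \eqref{MA} which lies below $v$ on $\partial Z$. So it lies below $v$ in $Z$, and
$$
\lambda(y)\le2A\sigma^{-2}+\kappa\le Cs^2D^{-4}.
$$
Together with \eqref{sharp} on $B(\xi,C_0s)$, this proves (2).

\step4 By (2), the integral of $\phi^p$ outside $B(\xi,\Lambda s)$ is at most $C\Lambda^{-2m}$. With \eqref{sharp}, this shows that the positive part of $\phi^p-(\T_kU_a)^p$ tends to zero in $L^1$. On the other hand $\int\phi^p\ge\nu=\lim\int(\T_kU_a)^p$. So the negative part also tends to zero in $L^1$, and (3) follows. \qed

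\bigskip
\noindent{\large PART II: Convergence result.}

\section{Blow-up analysis}\label{S4}

From now on $Y(M)>0$. Then $L$ has an inverse $G$ with a symmetric positive kernel. We use the standard estimates \cite{FS,Sa,NSW}
\begin{equation}\label{kernel}
C^{-1}d^{-2n}\le G\le Cd^{-2n},\qquad|\nabla_bG|\le Cd^{-2n-1},\qquad\|Gf\|_p\le C\|f\|_q .
\end{equation}
Let $G_\HH$ be the corresponding operator on $\HH$. In any frame, $s_k^{2n}G(\iota_k\cdot,\iota_k\cdot)\to G_\HH$ locally uniformly off the diagonal. Indeed, \eqref{kernel} gives equicontinuity, and every limit is a fundamental solution on $\HH$ that decays at infinity.

We shall also use
\begin{equation}\label{GV}
\int V_k^{p-1}\le Cs_k^n,\qquad G(V_k^{p-1})\le CV_k .
\end{equation}
The first bound is a direct computation. For the second, at a point $y$, split the integral according to whether $d(y,y')$ is larger or smaller than $\frac12(s_k+d(y,\xi_k))$.

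It is convenient to allow the \emph{trivial frame}, for which $s_k=1$, $\xi_k$ is fixed, and $\iota_k,\T_k$ are the identity. Its model space is $M$, its model operator is $G$, and its $V_k$ is comparable to $1$. The \emph{limit in a frame} of a bounded sequence $f_k\in L^b(M)$ is the weak local limit of $s_k^{2m/b}f_k\circ\iota_k$. It exists along a subsequence.

\begin{lemm}\label{compact}
Let $f_k$ be bounded in $L^q$, with limit $f$ in some frame. Then $s_k^n(Gf_k)\circ\iota_k$ converges in $L^b_{loc}$, for every $b<p$, to the image of $f$ under the model operator.
\end{lemm}

\begin{proof}
We work in the rescaled picture and split the kernel with continuous cut-offs. The part within distance $t$ of the diagonal has norm $O(t^2)$ on $L^q$. By H\"older's inequality, the points at distance more than $\Lambda$ contribute $O(\Lambda^{-n})$. The remaining kernels converge uniformly. This gives convergence in $L^q_{loc}$, and we interpolate with the bound in $L^p$.
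\end{proof}

For two frames, labelled $i$ and $j$, we put (omitting $k$)
$$
\varepsilon_{ij}=\Big(\frac{s_is_j}{(s_i+s_j+d(\xi_i,\xi_j))^2}\Big)^n .
$$
The frames are \emph{separated} if $\varepsilon_{ij}\to0$.

\begin{lemm}\label{overlap}
We have $\int\min(V_i,V_j)^p\le C\varepsilon_{ij}^{1+1/n}$.
\end{lemm}

\begin{proof}
Assume $s_i\le s_j$, and put $\Lambda=s_j+d(\xi_i,\xi_j)$ and $t=\frac12\Lambda\sqrt{s_i/s_j}$. The integral of $V_i^p$ outside $B(\xi_i,t)$ is at most $C(s_i/t)^{2m}$. Inside this ball $V_j\le Cs_j^n\Lambda^{-2n}$, so the integral of $V_j^p$ over it is at most $C(ts_j/\Lambda^2)^{2m}$. Both bounds are comparable to $(s_is_j/\Lambda^2)^m$.
\end{proof}

Given finitely many pairwise separated frames $i\in I$, we partition $M$ into measurable sets $A_i$, depending on $k$, such that $V_i=\max_jV_j$ on $A_i$. By Lemma \ref{overlap},
\begin{equation}\label{trunc}
\int_{M\setminus A_i}V_i^p\le C\sum_{j\ne i}\varepsilon_{ij}^{1+1/n}\to0 .
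\end{equation}
Approximating by compactly supported continuous functions, we deduce that
\begin{equation}\label{disjoint}
\|\one_{M\setminus A_i}\T_k^if\|_b\to0\qquad\text{for every }f\in L^b,\ 1<b<\infty .
\end{equation}
Thus copies placed in different frames have asymptotically disjoint supports. In particular, a copy placed in one frame tends to zero in $L^1_{loc}$ in every other frame. Also, if $f_k$ has limits $f^i$, then
\begin{equation}\label{lsc}
\sum_i\|f^i\|_b^b\le\liminf\|f_k\|_b^b .
\end{equation}

We say that $f_k\in L^b$ has \emph{profiles} $f^i$ if $\|f_k-\sum_i\T_k^if^i\|_b\to0$. By \eqref{disjoint}, this can be checked on each $A_i$ separately. Hence the property passes to continuous homogeneous functions of finitely many sequences, with the corresponding change of exponent.

The next statement is a decomposition of Struwe's type \cite{St}; compare \cite{GY,HSW}. We include a proof in the form that we need.

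\begin{prop}\label{struwe}
Let $u_k>0$ be smooth and bounded in $L^p$, with $Lu_k-u_k^{p-1}\to0$ in $L^q$. After passing to a subsequence, there are a trivial frame $i=0$ and pairwise separated frames $i=1,\dots,\ell$ in which $u_k$ has profiles $u^i$. Here $u^0$ is zero or a smooth positive solution of $Lu=u^{p-1}$, and $u^i=U_{a^i}$ with $a^i\in\Sg$ for $i\ge1$.
\end{prop}

\begin{proof}
Put $f_k=u_k^{p-1}$, so that $u_k-Gf_k\to0$ in $L^p$. By Lemma \ref{compact}, in any frame a subsequence of $u_k$ converges in $L^{p-1}_{loc}$ to a nonnegative solution $u\in L^p$ of $u=Gu^{p-1}$ or $u=G_\HH u^{p-1}$. By the regularity theory of \cite{JL1}, $u$ is zero or smooth and positive. In a nontrivial frame, the classification of Jerison--Lee \cite{JL2} shows that $u=0$ or $u=U_a$ for some $a$.

By \eqref{lsc}, the number of pairwise separated nontrivial frames with nonzero limit is bounded. Choose a subsequence and a family for which this number $\ell$ is maximal, and add the trivial frame. Put
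$$
\varrho_k=f_k-\sum_{i=0}^\ell\T_k^i(u^i)^{p-1},\qquad\mu_k=\sup_{\xi,s}\ s^{-n}\int_{B(\xi,s)}|\varrho_k| .
$$
We claim that $\mu_k\to0$. Take any sequence of balls and pass to a subsequence. If it is not separated from some frame $i$, then the balls have size comparable to $s_i$ and stay bounded in that frame, where $\varrho_k\to0$ in $L^1_{loc}$. Otherwise it is a new frame. In it $f_k\to0$ in $L^1_{loc}$ by maximality, and so do all the copies. This proves the claim.

We now use the argument of Hedberg and Adams \cite{He,Ad}. Let $\mathcal M$ be the maximal operator. A dyadic decomposition gives $|G\varrho_k|\le C(t^2\mathcal M\varrho_k+t^{-n}\mu_k)$ for all $t>0$. Optimizing in $t$,
$$
\|G\varrho_k\|_p\le C\mu_k^{2/(n+2)}\|\varrho_k\|_q^{n/(n+2)}\to0 .
$$
Finally, $G\T_k^i(u^i)^{p-1}-\T_k^iu^i\to0$ in $L^p$, by Lemma \ref{compact}, \eqref{GV} and dominated convergence.
\end{proof}

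\section{Proof of Theorem \ref{C}}\label{S5}

Suppose the theorem fails. Then there are contact forms $\theta_k$ of volume one, with curvature $R_k$ and average $\bar R_k$, such that
\begin{equation}\label{contra}
\frac1k\ge\bar R_k-R_*>k\,\|R_k-\bar R_k\|_{L^q(dV_{\theta_k})}^{1+1/k}.
\end{equation}
Write $\bar R_k\theta_k=u_k^{2/n}\theta_0$, and put $f_k=u_k^{p-1}$ and $e_k=Lu_k-f_k$. Then $\|e_k\|_q$ is comparable to the norm in \eqref{contra}, so it tends to zero. Moreover $\int u_k^p=\int u_kLu_k=\bar R_k^m$.

For $f\ge0$ we consider the dual functional
$$
\mathcal D(f)=\frac1q\int f^q-\frac12\int f\,Gf .
$$
Since $\frac1q-\frac12=\frac1{2m}$ and $f_k=Lu_k-e_k$, we have
\begin{equation}\label{dual}
\mathcal D(f_k)=\frac{\bar R_k^m}{2m}-\frac12\int e_kGe_k,\qquad f_k^{q-1}-Gf_k=Ge_k .
\end{equation}

Apply Proposition \ref{struwe}. Let $I=\{0,\dots,\ell\}$ if $u^0>0$, and $I=\{1,\dots,\ell\}$ if $u^0=0$. In the second case all terms below with index $0$ are absent. Let $A_i$, $i\in I$, be the partition from Section \ref{S4}. We have
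\begin{equation}\label{level}
R_*^m=\int(u^0)^p+\ell\nu .
\end{equation}
We pass to subsequences without further mention.

\step1 \emph{Finite dimensional families.} For $i\in I$, let $G^i$ be the model operator, and put $f^i=(u^i)^{p-1}$ and $W^i=(p-1)(u^i)^{p-2}$. The operator $\sqrt{W^i}\,G^i\sqrt{W^i}$ is compact and self-adjoint on $L^2$. Let $\sqrt{W^i}\,\psi^i_l$ be a basis of the span of its eigenfunctions with eigenvalue at least one. There is $\delta_0>0$ such that
\begin{equation}\label{gap}
\int h\,G^ih\le(1-\delta_0)\int\frac{h^2}{W^i}\qquad\text{if }\int h\psi^i_l=0\text{ for all }l .
\end{equation}

For $i\ge1$ the Cayley transform identifies the eigenspaces with the spaces of spherical harmonics of bidegree $(j,j')$. The eigenvalues are
$$
\frac{n(n+2)}{(n+2j)(n+2j')} .
$$
So the $\psi^i_l$ correspond to $j+j'\le1$, and we may take them to be $U_a$ and its $2n+2$ real partial derivatives in $a$, at $a=a^i$. It follows that the map
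$$
(\alpha,a)\mapsto\Big(\int(\alpha U_a^{p-1}-f^i)\psi^i_l\Big)_l
$$
is a local diffeomorphism at its zero $(1,a^i)$.

For $i=0$ and small $\sigma=(\sigma_l)$, we solve for $\bar f_\sigma\in C^0(M)$ near $f^0$ and numbers $\Lambda_l(\sigma)$:
\begin{equation}\label{LS}
\bar f_\sigma^{\,q-1}-G\bar f_\sigma=\sum_l\Lambda_l(\sigma)\psi^0_l,\qquad\int(\bar f_\sigma-f^0)\psi^0_l=\sigma_l .
\end{equation}
The linearized problem at $f^0$ is Fredholm of index zero, and it is injective by \eqref{gap}. The implicit function theorem gives a solution that is real analytic in $\sigma$. The gradient of $\sigma\mapsto\mathcal D(\bar f_\sigma)$ is $\Lambda(\sigma)$. By the \L ojasiewicz inequality, for some $\gamma\in(0,1)$,
\begin{equation}\label{loj}
\mathcal D(\bar f_\sigma)\le\frac1{2m}\int(u^0)^p+C|\Lambda(\sigma)|^{1+\gamma}.
\end{equation}

\step2 \emph{Choice of a competitor.} For $i\ge1$, apply Theorem \ref{B} in the frame $i$, with $K$ a small closed ball about $a^i$ and with $\eta_k=(\bar R_k-R_*)/k$. Call the resulting functions $\phi^i_{k,a}$. For parameters $X=(\sigma,(\alpha_i,a_i)_{i\ge1})$ near $X_*=(0,(1,a^i)_{i\ge1})$, put
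$$
g^0=\bar f_\sigma,\qquad g^i=\alpha_i(\phi^i_{k,a_i})^{p-1},\qquad g_k(X)=\sum_{i\in I}\one_{A_i}\,g^i .
$$
By Theorem \ref{B}(3), $g_k(X)$ has profiles $\bar f_\sigma$ and $\alpha_iU_{a_i}^{p-1}$, uniformly in $X$. Consider the continuous maps
$$
X\mapsto\Big(\int(g_k(X)-f_k)\,\T_k^i\psi^i_l\Big)_{i,l}.
$$
They converge uniformly near $X_*$. By Step 1, the limit is a local diffeomorphism vanishing at $X_*$. By the Brouwer degree, they have zeros $X_k\to X_*$.

From now on we use these parameters. We write $g_k=g_k(X_k)$ and $h_k=g_k-f_k$. Then $g_k$ and $f_k$ both have profiles $f^i$, and
\begin{equation}\label{orth}
\int h_k\,\T_k^i\psi_l^i=0\qquad\text{for all }i,l .
\end{equation}

\step3 \emph{Convexity.} Define $W_k>0$ and $Q_k$ by
$$
\frac1{W_k}=2(q-1)\int_0^1(1-t)(f_k+th_k)^{q-2}\,dt,\qquad Q_k=\int\frac{h_k^2}{W_k}.
$$
By Taylor's formula and \eqref{dual},
\begin{equation}\label{taylor}
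\mathcal D(g_k)-\mathcal D(f_k)=\int h_kGe_k+\frac12Q_k-\frac12\int h_kGh_k .
\end{equation}
Since $h_k\to0$ in $L^q$, this shows that $Q_k\to0$.

The weight $W_k$ is a continuous function of $(f_k,g_k)$, homogeneous of degree $2-q$. It satisfies
\begin{equation}\label{Wbound}
W_k\le(p-1)\max(f_k,g_k)^{2-q},
\end{equation}
with equality where $f_k=g_k$. So $\sqrt{W_k}$ has profiles $\sqrt{W^i}$ in $L^{2m}$. In particular $\|h_k\|_q^2\le CQ_k$ by H\"older's inequality.

We claim that $\int h_kGh_k\le(1-\delta_0/2)Q_k$ for large $k$. We may assume $Q_k>0$. Write $\hat h_k=h_k/\sqrt{Q_k}=\sqrt{W_k}\,\chi_k$, where $\|\chi_k\|_2=1$. Let $\chi^i$ be the limit of $\chi_k$ in the frame $i$. By \eqref{lsc}, $\sum_i\|\chi^i\|_2^2\le1$.

The limit of $\hat h_k\in L^q$ in the frame $i$ is $h^i=\sqrt{W^i}\chi^i$. By \eqref{orth}, it is orthogonal to all the $\psi^i_l$. Now
$$
\int\hat h_kG\hat h_k=\sum_i\int\big(\T_k^i\sqrt{W^i}\big)\,\chi_k\,G\hat h_k+o(1)\longrightarrow\sum_i\int h^i\,G^ih^i .
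$$
To pass to the limit, we approximate $\sqrt{W^i}$ in $L^{2m}$ by compactly supported continuous functions and use Lemma \ref{compact} with $b=2$. By \eqref{gap} the limit is at most $1-\delta_0$, and the claim follows.

Inserting the claim in \eqref{taylor} and using Young's inequality, we obtain
\begin{equation}\label{convex}
\mathcal D(f_k)\le\mathcal D(g_k)+C\|e_k\|_q^2-cQ_k .
\end{equation}

\step4 \emph{The energy of the competitor.} Let $\phi=\phi^i_{k,a_i}$ and $S=\int\phi^p\ge\nu$. By the Cauchy--Schwarz inequality and Theorem \ref{B}(1),
$$
\int\phi^{p-1}G\phi^{p-1}\ge\frac{S^2}{\nu+\eta_k}.
$$
Therefore, for $i\ge1$,
\begin{equation}\label{one}
\mathcal D(g^i)\le\max_{\alpha>0}\Big(\frac{\alpha^q}qS-\frac{\alpha^2S^2}{2(\nu+\eta_k)}\Big)=\frac{(\nu+\eta_k)^m}{2m\,S^n}\le\frac\nu{2m}+C\eta_k .
\end{equation}

By Theorem \ref{B}(2) and \eqref{GV}, we have $g^i\le CV_i^{p-1}$ and $Gg^i\le CV_i$. These bounds also hold for $i=0$. Hence
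$$
\mathcal D(\one_{A_i}g^i)\le\mathcal D(g^i)+\int_{M\setminus A_i}g^i\,Gg^i\le\mathcal D(g^i)+C\int_{M\setminus A_i}V_i^p .
$$
The sets $A_i$ are disjoint, so
$$
\mathcal D(g_k)=\sum_i\mathcal D(\one_{A_i}g^i)-\sum_{i<j}\int_{A_j}g^j\,G(\one_{A_i}g^i).
$$
Since the profiles are positive, the integral of $g^i$ over $A_i\cap B(\xi_i,s_i)$ is at least $cs_i^n$. By the lower bound in \eqref{kernel}, the $(i,j)$ term in the last sum is thus at least $c\,\varepsilon_{ij}$. By \eqref{trunc}, the truncation errors are $o(\sum\varepsilon_{ij})$.

Combining this with \eqref{level}, \eqref{loj} and \eqref{one}, we get
\begin{equation}\label{energy}
\mathcal D(g_k)\le\frac{R_*^m}{2m}+C\eta_k+C|\Lambda(\sigma)|^{1+\gamma}-c\sum_{i<j}\varepsilon_{ij}.
\end{equation}

\step5 \emph{The regular part.} Suppose $0\in I$. Note that $\varepsilon_{0i}$ is comparable to $s_i^n$, and put $\Sigma=\sum_{i\ge1}s_i^n$. We claim that
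\begin{equation}\label{Lambda}
|\Lambda(\sigma)|\le C\big(\|e_k\|_q+Q_k+\Sigma\big).
\end{equation}
Let $\dot f=\partial\bar f_\sigma/\partial\sigma_l$, which is bounded in $C^0$. Differentiating \eqref{LS} gives
$$
(q-1)\bar f_\sigma^{\,q-2}\dot f-G\dot f=\sum_j(\partial_l\Lambda_j)\psi_j^0,\qquad\int\dot f\psi^0_j=\delta_{jl}.
$$
We expand the second identity in \eqref{dual} at $\bar f_\sigma$ and integrate against $\dot f$. This gives
\begin{equation}\label{expand}
\int\dot f\,Ge_k=\Lambda_l+\sum_j\partial_l\Lambda_j\int\psi_j^0(f_k-\bar f_\sigma)+\int\dot f\,\mathcal N .
\end{equation}
Since $\bar f_\sigma$ lies between two positive constants, the remainder satisfies
$$
|\mathcal N|\le C\min\big(|f_k-\bar f_\sigma|^2,\,|f_k-\bar f_\sigma|\big).
$$

On $A_i$ with $i\ge1$ we have $V_i\ge V_0\ge c$, so $g_k+\bar f_\sigma\le CV_i^{p-1}$ there. On $A_0$ we have $g_k=\bar f_\sigma$. By \eqref{GV}, $\|g_k-\bar f_\sigma\|_1\le C\Sigma$. By \eqref{orth}, we may replace $f_k$ by $g_k$ in the middle term of \eqref{expand}. So this term is $O(\Sigma)$.

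It remains to bound $\mathcal N$. On $A_0$, \eqref{Wbound} gives $W_k\le C(1+|h_k|)^{2-q}$, hence $|\mathcal N|\le Ch_k^2/W_k$. On $A_i$ with $i\ge1$, we have $|\mathcal N|\le C|h_k|+CV_i^{p-1}$. Wherever $|h_k|\ge V_i^{p-1}$ in this set, \eqref{Wbound} gives $h_k^2/W_k\ge c|h_k|^q\ge c|h_k|$. Therefore $\int|\mathcal N|\le C(Q_k+\Sigma)$, and \eqref{Lambda} follows.

\step6 \emph{Conclusion.} Since $Q_k\to0$ and $\Sigma\to0$, \eqref{Lambda} gives
$$
|\Lambda(\sigma)|^{1+\gamma}\le C\|e_k\|_q^{1+\gamma}+o(1)\Big(Q_k+\sum_{i<j}\varepsilon_{ij}\Big).
$$
The last term is absorbed by the negative terms in \eqref{convex} and \eqref{energy}. If $0\notin I$, there is no $\Lambda$ term and we take $\gamma=\frac12$. In both cases \eqref{dual} yields
$$
\bar R_k^m-R_*^m\le C\|e_k\|_q^{1+\gamma}+C\eta_k .
$$
By the choice of $\eta_k$, we conclude that $\bar R_k-R_*\le C\|e_k\|_q^{1+\gamma}$ for large $k$. This contradicts \eqref{contra}. \qed

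\section{Proof of Theorem \ref{A}}\label{S6}

By \cite{Ho}, the solution $\theta(t)=u^{2/n}\theta_0$ exists for all time. The flow preserves the volume, which we normalize to be one. We have
\begin{equation}\label{evol}
\partial_tu^{p-1}=\frac{n+2}2\big(\bar Ru^{p-1}-Lu\big),\qquad\frac{d\bar R}{dt}=-n\,\omega(t)^2,
\end{equation}
where now $\omega(t)=\|R-\bar R\|_{L^2(dV_\theta)}$. So $\bar R$ decreases to a limit $R_*\ge Y(M)>0$. The curvature satisfies
$$
\partial_tR=-m\Delta_{b,\theta}R+R(R-\bar R).
$$
By the maximum principle $R\ge-C$, and hence $\partial_tu\le Cu$.

\step1 \emph{Convergence in $L^p$.} Put $\delta(t)=\bar R-R_*$. If $\delta$ vanishes at some time, the flow is stationary from then on. Otherwise, since $q<2$, Theorem \ref{C} gives $\delta\le C\omega^{1+\gamma}$ for large $t$. By \eqref{evol},
$$
\delta'\le-c\,\delta^{2/(1+\gamma)},\qquad-\big(\delta^{\gamma/(1+\gamma)}\big)'\ge c\,\omega .
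$$
Therefore $\int_t^\infty\omega\le Ct^{-\gamma/(1-\gamma)}$. Since $\|\partial_tu^{p/2}\|_2=\frac m2\omega$, the function $u^{p/2}$ converges in $L^2$ at this rate. In particular $u$ converges in $L^p$ to a limit $u_\infty$.

\step2 \emph{Upper bound.} By Step 1, the functions $u^{p-2}$ form a precompact set in $L^m$. By the Sobolev inequality, for every $\tau>0$,
$$
\int u^{p-2}\varphi^2\le\tau\int\varphi L\varphi+C_\tau\int\varphi^2
$$
for all $\varphi$, uniformly in $t$. Fix $j\ge1$, and let $\varphi=u^j$ and $I_j=\int u^{p-2}\varphi^2$. Multiplying \eqref{evol} by $u^{2j-1}$ and integrating, we obtain
$$
I_j'\le-c\int\varphi L\varphi+CI_j+C\int\varphi^2\le-I_j+C\,I_j^{2j/(2j+p-2)}.
$$
So $u$ is bounded in $L^b$ for every finite $b$.

Integrating \eqref{evol} in time shows that $L\int_{t-1}^tu$ is bounded in every $L^b$. By \eqref{kernel}, $\int_{t-1}^tu$ is then uniformly bounded. Since $\partial_tu\le Cu$, we get $u(t)\le C\int_{t-1}^tu\le C$.

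\step3 \emph{Lower bound.} From $R\ge-C$ and $u\le C$ we get $(L+C_1)u\ge0$ for a large constant $C_1$. The Green function of $L+C_1$ has a positive lower bound. Hence
$$
u\ge c\int(L+C_1)u\ge c\int u\ge c\int u^p=c .
$$

\step4 \emph{Smooth convergence.} By Steps 2 and 3, \eqref{evol} is a uniformly subparabolic equation for $u^{p-1}$, in divergence form with bounded coefficients and bounded right hand side. The De Giorgi--Nash--Moser estimates \cite{SC,Stu} give a uniform H\"older bound for $t\ge1$. The Schauder estimates \cite{BrBr} then give uniform bounds for all derivatives.

Interpolating with Step 1, we find $\|u(t)-u_\infty\|_{C^j}=O(t^{-\alpha})$ for every $j$ and every $\alpha<\gamma/(1-\gamma)$. Since $\omega$ is integrable in time, $\theta_\infty=u_\infty^{2/n}\theta_0$ has constant curvature $R_*$. This completes the proof of Theorem \ref{A}. \qed

\begin{thebibliography}{99}
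\bibitem{Ad} D. R. Adams, \emph{A note on Riesz potentials}, Duke Math. J. 42 (1975).
\bibitem{APH} C. Afeltra, A. Pinamonti and P. T. Ho, \emph{A non-convergence phenomenon for the CR Yamabe flow}, arXiv:2606.27164.
\bibitem{BC} A. Bahri and J.-M. Coron, \emph{On a nonlinear elliptic equation involving the critical Sobolev exponent: the effect of the topology of the domain}, Comm. Pure Appl. Math. 41 (1988).
\bibitem{BB} E. Bedford and D. Burns, \emph{Holomorphic mapping of annuli in $\C^n$ and the associated extremal function}, Ann. Scuola Norm. Sup. Pisa 6 (1979).
\bibitem{BeBe} R. Berman and B. Berndtsson, \emph{Convexity of the K-energy on the space of K\"ahler metrics and uniqueness of extremal metrics}, J. Amer. Math. Soc. 30 (2017).
\bibitem{BdM} L. Boutet de Monvel, \emph{Int\'egration des \'equations de Cauchy--Riemann induites formelles}, S\'eminaire Goulaouic--Lions--Schwartz (1974--75), Exp. 9.
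\bibitem{BrBr} M. Bramanti and L. Brandolini, \emph{Schauder estimates for parabolic nondivergence operators of H\"ormander type}, J. Differential Equations 234 (2007).
\bibitem{Br1} S. Brendle, \emph{Convergence of the Yamabe flow for arbitrary initial energy}, J. Differential Geom. 69 (2005).
\bibitem{Br2} S. Brendle, \emph{Convergence of the Yamabe flow in dimension 6 and higher}, Invent. Math. 170 (2007).
\bibitem{ChCh} S.-C. Chang and J.-H. Cheng, \emph{The Harnack estimate for the Yamabe flow on CR manifolds of dimension 3}, Ann. Global Anal. Geom. 21 (2002).
\bibitem{CG} S.-Y. A. Chang and Y. Ge, \emph{On the problem of filling by a Poincar\'e--Einstein metric in dimension 4}, arXiv:2509.18430.
\bibitem{CLP} X. Chen, L. Li and M. P\u aun, \emph{Approximation of weak geodesics and subharmonicity of Mabuchi energy}, Ann. Fac. Sci. Toulouse 25 (2016).
\bibitem{Che} J.-H. Cheng, \emph{Positive mass theorem and the Yamabe equation on CR manifolds}, arXiv:2606.19801.
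\bibitem{CC} J.-H. Cheng and H.-L. Chiu, \emph{Positive mass theorem and the CR Yamabe equation on 5-dimensional contact spin manifolds}, Adv. Math. 404 (2022).
\bibitem{CCY} J.-H. Cheng, H.-L. Chiu and P. Yang, \emph{Uniformization of spherical CR manifolds}, Adv. Math. 255 (2014).
\bibitem{CMY1} J.-H. Cheng, A. Malchiodi and P. Yang, \emph{A positive mass theorem in three dimensional Cauchy--Riemann geometry}, Adv. Math. 308 (2017).
\bibitem{CMY2} J.-H. Cheng, A. Malchiodi and P. Yang, \emph{On the Sobolev quotient of three-dimensional CR manifolds}, Rev. Mat. Iberoam. 39 (2023).
\bibitem{De} J.-P. Demailly, \emph{Complex analytic and differential geometry}, Institut Fourier, 2012.
\bibitem{DJ} S. Dutta and M. Javaheri, \emph{Rigidity of conformally compact manifolds with the round sphere as the conformal infinity}, Adv. Math. 224 (2010).
\bibitem{FS} G. B. Folland and E. M. Stein, \emph{Estimates for the $\bar\partial_b$ complex and analysis on the Heisenberg group}, Comm. Pure Appl. Math. 27 (1974).
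\bibitem{Ga} N. Gamara, \emph{The CR Yamabe conjecture: the case $n=1$}, J. Eur. Math. Soc. 3 (2001).
\bibitem{GY} N. Gamara and R. Yacoub, \emph{CR Yamabe conjecture: the conformally flat case}, Pacific J. Math. 201 (2001).
\bibitem{Gu} B. Guan, \emph{The Dirichlet problem for complex Monge--Amp\`ere equations and regularity of the pluri-complex Green function}, Comm. Anal. Geom. 6 (1998).
\bibitem{GL} B. Guan and Q. Li, \emph{Complex Monge--Amp\`ere equations and totally real submanifolds}, Adv. Math. 225 (2010).
\bibitem{HL} F. R. Harvey and H. B. Lawson, \emph{On boundaries of complex analytic varieties I}, Ann. of Math. 102 (1975).
\bibitem{He} L. I. Hedberg, \emph{On certain convolution inequalities}, Proc. Amer. Math. Soc. 36 (1972).
\bibitem{Ho} P. T. Ho, \emph{The long-time existence and convergence of the CR Yamabe flow}, Commun. Contemp. Math. 14 (2012).
\bibitem{HSW} P. T. Ho, W. Sheng and K. Wang, \emph{Convergence of the CR Yamabe flow}, Math. Ann. 373 (2019).
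\bibitem{JL1} D. Jerison and J. M. Lee, \emph{The Yamabe problem on CR manifolds}, J. Differential Geom. 25 (1987).
\bibitem{JL2} D. Jerison and J. M. Lee, \emph{Extremals for the Sobolev inequality on the Heisenberg group and the CR Yamabe problem}, J. Amer. Math. Soc. 1 (1988).
\bibitem{JL3} D. Jerison and J. M. Lee, \emph{Intrinsic CR normal coordinates and the CR Yamabe problem}, J. Differential Geom. 29 (1989).
\bibitem{Le} L. Lempert, \emph{Algebraic approximations in analytic geometry}, Invent. Math. 121 (1995).
\bibitem{LQS} G. Li, J. Qing and Y. Shi, \emph{Gap phenomena and curvature estimates for conformally compact Einstein manifolds}, Trans. Amer. Math. Soc. 369 (2017).
\bibitem{LL} S.-Y. Li and H.-S. Luk, \emph{An explicit formula for the Webster pseudo-Ricci curvature on real hypersurfaces and its application for characterizing balls in $\C^n$}, Comm. Anal. Geom. 14 (2006).
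\bibitem{NSW} A. Nagel, E. M. Stein and S. Wainger, \emph{Balls and metrics defined by vector fields I}, Acta Math. 155 (1985).
\bibitem{SC} L. Saloff-Coste, \emph{A note on Poincar\'e, Sobolev, and Harnack inequalities}, Int. Math. Res. Not. (1992).
\bibitem{Sa} A. S\'anchez-Calle, \emph{Fundamental solutions and geometry of the sum of squares of vector fields}, Invent. Math. 78 (1984).
\bibitem{SS} H. Schwetlick and M. Struwe, \emph{Convergence of the Yamabe flow for ``large'' energies}, J. Reine Angew. Math. 562 (2003).
\bibitem{SW} W. Sheng and K. Wang, \emph{The exponential convergence of the CR Yamabe flow}, Sci. China Math. 63 (2020).
\bibitem{Si} L. Simon, \emph{Asymptotics for a class of non-linear evolution equations, with applications to geometric problems}, Ann. of Math. 118 (1983).
\bibitem{St} M. Struwe, \emph{A global compactness result for elliptic boundary value problems involving limiting nonlinearities}, Math. Z. 187 (1984).
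\bibitem{Stu} K.-T. Sturm, \emph{Analysis on local Dirichlet spaces III}, J. Math. Pures Appl. 75 (1996).
\bibitem{Ta} Y. Takeuchi, \emph{Nonnegativity of the CR Paneitz operator for embeddable CR manifolds}, Duke Math. J. 169 (2020).
\bibitem{Ye} R. Ye, \emph{Global existence and convergence of Yamabe flow}, J. Differential Geom. 39 (1994).
\bibitem{Zh} Y. Zhang, \emph{The contact Yamabe flow on K-contact manifolds}, Sci. China Ser. A 52 (2009).
\end{thebibliography}

\end{document}
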